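\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ex}[1]{\mathrm{e}^{#1}}

\begin{document}

\title{The boundary Liouville field for all $c>1$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a gas on the circle, whose Dyson--Schwinger equations discretise the Virasoro algebra, converges to the boundary Liouville field for every central charge $c>1$. The boundary Liouville measure thus continues to the whole strong coupling range $1<c<25$ as a positive, diffeomorphism covariant measure.
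\end{abstract}

\section{Introduction}

The central charge of Liouville theory is $c=1+6Q^2$, where $Q=b+b^{-1}$. The background charge $Q$ is positive in two regimes:
\begin{equation}
b>0 \quad (c\geq 25) \qquad \text{and} \qquad |b|=1,\ \ \mathrm{Re}\, b>0 \quad (1<c\leq 25)\;.
\label{range}
\end{equation}
The second, strongly coupled, regime is an old problem, and one of the motivations for putting the exchange algebra of \cite{GN} on a lattice \cite{Ba,FKV}. Babelon, Kozlowski and Pasquier \cite{BKP} identified such a lattice theory with a Toda chain. They suggested that discretisation could produce explicit continuum representations of the Virasoro algebra, whatever the central charge.

For $c>25$, Liouville theory has an explicit realisation as a positive measure on fields \cite{DKRV,HRV}. We consider the theory on the disc with a boundary cosmological constant \cite{FZZ,Te} and no bulk one. It is determined by its boundary field, a real distribution $\vp=\sum_k \vp_k\ex{\ii k\theta}$. Let $\Pb$ be the free field law of the non-zero modes: the $\vp_k$, $k>0$, are independent complex Gaussians with $\E|\vp_k|^2=1/k$. For $0<b<1$, let $M$ be the Gaussian multiplicative chaos, that is the Wick ordered measure $\ex{b(\vp-\vp_0)}\dd\theta/2\pi$, and let $|M|$ be its mass. The boundary Liouville measure is
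\begin{equation}
\fm_Q \;=\; \exp\big(-\Gamma(1-b^2)\,\ex{b\vp_0}\,|M|\big)\; \dd\vp_0\otimes\Pb\;,\qquad Q>2\;.
\label{Liouville}
\end{equation}

This construction stops at $Q=2$, the so-called $c=1$ barrier for the matter central charge $26-c$. Beyond it, $b$ is not real and the potential is neither defined nor positive. The probabilistic work on $Q<2$ builds random geometries out of free or critical fields \cite{GHPR,AG}, and a no-go theorem for a local volume measure on those geometries is proved in \cite{BGS}. We show that, although the potential is lost, the measure \eqref{Liouville} survives all the way down to $c=1$.

\medskip
\noindent{\bf Theorem.} {\it For $s>0$ and every polynomial $F$ in the non-zero modes, the integral $\int \ex{s\vp_0}F\,\dd\fm_Q$ extends from $Q>2$ to a real analytic function of $Q>0$. For each $Q>0$, these numbers are the integrals against a unique positive measure $\fm_Q$ on the real distributions on the circle. This measure has the following properties.
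\begin{itemize}
\item[{\rm (i)}] One has
\begin{equation}
\int \ex{s\vp_0}\,\dd\fm_Q \;=\;\cZ(s)\;:=\;\frac{\Gamma(1+bs)\,\Gamma(1+s/b)}{s}\;.
\label{Z}
\end{equation}
The probability measure $\nu_s=\ex{s\vp_0}\fm_Q/\cZ(s)$ is the continuum limit of the gas \eqref{gas}: any finite set of modes of the field \eqref{field} converges in law and in moments.
\item[{\rm (ii)}] The moments of the non-zero modes under $\nu_s$ are given, through \eqref{Shap}, by the Shapovalov form of the Virasoro Verma module with $c=1+6Q^2$ and $\Delta=(Q^2-s^2)/4$. Their law is the only one with finite moments that obeys the Ward identities \eqref{Ward}.
\item[{\rm (iii)}] Under $\vp\mapsto\vp\circ f+Q\log f'$, $f\in\mathrm{Diff}_+(S^1)$, the measure $\fm_Q$ is quasi-invariant, with the cocycle of the free action, see \eqref{cov}.
\item[{\rm (iv)}] For $Q<2$, the measure $\fm_Q$ is singular with respect to $\dd\vp_0\otimes\Pb$.
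\end{itemize}}

The substance of the theorem is positivity. It comes from a discretisation which is a positive measure in both regimes \eqref{range} and is symmetric under $b\leftrightarrow b^{-1}$ before any limit is taken. We follow the programme of \cite{BKP}, but our model is not their chain. It is the integrand of Moore, Nekrasov and Shatashvili \cite{MNS}, in its multiplicative form, read as a grand canonical gas. Felder and M\"uller-Lennert \cite{FM} used its positivity, for the same range of parameters, to prove equidistribution at fixed coupling and to bound instanton sums. Its partition function was computed in \cite{BFPRW}. The identities that we derive for it are a version of Nekrasov's Dyson--Schwinger equations \cite{Ne}, whose link with the deformed Virasoro algebra is explained in \cite{KP} and whose use in probability goes back to \cite{BGG}. To our knowledge, the scaling limit of the gas has not been obtained before, even for $c>25$.

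For $Q>2$, equation \eqref{Z} is the Fyodorov--Bouchaud formula \cite{FB}, proved by Remy \cite{Re}. Its self-duality was pointed out in \cite{FLR}. For the free field, Ward identities of our type and a uniqueness statement appear in \cite{BJ}.

We proceed in five steps. Section \ref{cont} solves the Ward identities in the continuum, by algebra alone. Section \ref{disc} introduces the gas and its exact Ward identities. The continuum limit is taken in Section \ref{lim}, and the identities are integrated to the diffeomorphism group in Section \ref{diff}. Section \ref{regimes} recovers \eqref{Liouville} at weak coupling and proves singularity at strong coupling. Throughout, $b$ is as in \eqref{range}.

\section{Virasoro Ward identities in the continuum}
\label{cont}

An orientation preserving diffeomorphism $f$ of the circle acts on fields by
\[
\vp^f=\vp\circ f+Q\log f' \;,\qquad (\vp^g)^f=\vp^{g\circ f}\;.
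\]
A vector field $v$ thus moves $\vp$ in the direction $v\vp'+Qv'$. For $v=\ex{\ii n\theta}$, the derivative in this direction is $\ii\delta_n$, where
\[
\delta_n=\sum_{k\in\mathbb{Z}}k\vp_k\pa_{k+n}+nQ\,\pa_n\;,\qquad \pa_k=\frac{\pa}{\pa\vp_k}\;.
\]
Let $S(\vp)=\sum_{k>0}k\vp_k\vp_{-k}$ be the free action, and put $\Theta_n=\delta_nS$ for smooth $\vp$. All but finitely many terms cancel in pairs. One finds $\Theta_0=0$ and, for $n>0$,
\begin{equation}
\Theta_n=n^2Q\,\vp_{-n}-\sum_{0<j<n}j(n-j)\,\vp_{-j}\vp_{j-n}\;,\qquad \Theta_{-n}=-\overline{\Theta_n}\;.
\label{Theta}
\end{equation}
If a measure is formally $\ex{-S+s\vp_0}$ times an invariant one, an integration by parts leads to the Ward identities
\begin{equation}
\E\big[W_n^sF\big]=0\;,\qquad W^s_n=\delta_n-\Theta_n-sn\,\vp_{-n}\;.
\label{Ward}
\end{equation}
We take \eqref{Ward} as a definition, with $F$ in the algebra $\cP=\Cx[\vp_k : k\neq0]$. For a positive measure, the identities with $n<0$ are the complex conjugates of those with $n>0$.

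\medskip
{\bf The Fock module.} Let $\cF=\Cx[\vp_{-1},\vp_{-2},\dots]=\bigoplus_d\cF_d$, where $\vp_{-k}$ has level $k$. Equip it with the scalar product $(\cdot,\cdot)$, antilinear on the left, such that $\|1\|=1$ and $\vp_{-k}^\dagger=\pa_{-k}/2k$. For $s\in\Cx$ and $n>0$, set
\begin{align*}
L_{-n}(s)&=n(nQ+s)\,\vp_{-n}-\sum_{0<j<n}j(n-j)\,\vp_{-j}\vp_{j-n}+\sum_{j>0}(j+n)\,\vp_{-j-n}\pa_{-j}\;,\\
L_{n}(s)&=\tfrac12(nQ-s)\,\pa_{-n}-\tfrac14\sum_{0<j<n}\pa_{-j}\pa_{j-n}+\sum_{j>0}j\,\vp_{-j}\pa_{-j-n}\;,
\end{align*}
and let $L_0(s)$ act on $\cF_d$ by $\Delta+d$, where $\Delta=(Q^2-s^2)/4$. This is the usual oscillator representation of the Virasoro algebra with $c=1+6Q^2$ \cite{KR}. Indeed, for $n\neq 0$ it reads $L_n=\sum_{k\neq0,n}a_ka_{n-k}+\ii(nQ-s)a_n$ in terms of $a_{-k}=\ii k\vp_{-k}$ and $a_k=-\frac{\ii}{2}\pa_{-k}$, $k>0$. Moreover
\begin{equation}
L_n(s)^\dagger=L_{-n}(-\bar s)\;.
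\label{adj}
\end{equation}

We claim that, for $\mathrm{Re}\,s>-Q$ and $d\geq1$,
\begin{equation}
\cF_d=\sum_{n=1}^dL_{-n}(s)\,\cF_{d-n}\;.
\label{gen}
\end{equation}
To see this, consider a form of the collective Calogero--Sutherland Hamiltonian \cite{AMOS},
\[
\sum_{n>0}L_{-n}(s)\,\pa_{-n}=H_0-H_1+2H_1^\dagger\;,
\]
\[
H_0=\sum_{n>0}n(nQ+s)\,\vp_{-n}\pa_{-n}\;,\qquad H_1=\sum_{j,k>0}jk\,\vp_{-j}\vp_{-k}\pa_{-j-k}\;.
\]
Conjugate it by the operator which multiplies a monomial with $m$ factors by $2^{m/2}$. The result is $H_0+\sqrt2\,(H_1^\dagger-H_1)$, whose Hermitian part is positive definite on $\cF_d$. The Hamiltonian is therefore invertible on $\cF_d$, which gives \eqref{gen}.

By \eqref{gen} and a count of dimensions, the ordered monomials $L_{-\lambda}(s)1$, with $\lambda$ a partition, form a basis of $\cF$. Thus $\cF$ is the Verma module of weight $\Delta$, and
\[
R(s)\,L_{-\lambda}(s)1=L_{-\lambda}(-s)1
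\]
defines an operator intertwining $L_n(s)$ with $L_n(-s)$. This is the reflection operator of \cite{ZZ,MO}. By \eqref{adj}, the bilinear form $\langle g,f\rangle_s=(\bar g,R(s)f)$, where the bar conjugates coefficients, obeys $\langle L_ng,f\rangle_s=\langle g,L_{-n}f\rangle_s$. It is therefore the Shapovalov form. In particular it is symmetric, so that $R(s)$ is self-adjoint for real $s$.

On $\cF_d$, the matrix $R(s)$ is rational in $(Q,s)$ and has no pole for $Q>0$, $\mathrm{Re}\,s>-Q$. For imaginary $s$, equation \eqref{adj} shows that the Gram matrices of the two families $L_{-\lambda}(\pm s)1$ depend only on $c$ and $\Delta$. They coincide, so $R(s)$ is unitary. It is then regular at $s=\infty$, and the maximum principle yields
\begin{equation}
\|R(s)\|\leq1\qquad\text{for}\quad\mathrm{Re}\,s\geq0\;.
\label{contr}
\end{equation}

\medskip
{\bf Solution of the identities.} From now on $s>0$. Identify $\cP$ with $\cF\otimes\cF$ by $g\otimes f=g(\vp_1,\vp_2,\dots)f(\vp_{-1},\vp_{-2},\dots)$, and introduce the Wick map with half the free variance,
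\[
\mathsf{w}=\exp\Big(-\sum_{k>0}\frac{\pa_k\pa_{-k}}{2k}\Big)\;,\qquad
\mathsf{w}^{-1}\,k\vp_k\,\mathsf{w}=k\vp_k+\tfrac12\,\mathrm{sgn}(k)\,\pa_{-k}\;.
\]
Then, for $n\geq0$,
\begin{equation}
\mathsf{w}^{-1}\,W^s_n\,\mathsf{w}=L_n(s)\otimes1-1\otimes L_{-n}(s)\;.
\label{split}
\end{equation}
This is clear for $n=0$. For $n>0$, the conjugation adds $-\frac12\sum\pa_j\pa_{n-j}$ to $\delta_n$, and it adds
\[
\sum j\vp_{-j}\pa_{n-j}+\tfrac14\sum\pa_j\pa_{n-j}-\tfrac12(nQ+s)\pa_n
\]
to $-\Theta_n-sn\vp_{-n}$, all sums being over $0<j<n$. The first sum in this display cancels the terms $-n<k<0$ of $\delta_n$, and what remains is \eqref{split}.

By \eqref{gen} and \eqref{split}, there is exactly one linear form $\ell_s$ on $\cP$ such that $\ell_s(1)=1$ and $\ell_s\circ W^s_n=0$ for all $n\geq0$. It is given by
\begin{equation}
\ell_s\big(\mathsf{w}(g\otimes f)\big)=\langle g,f\rangle_s\;.
\label{Shap}
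\end{equation}
We shall need uniqueness in a finite dimensional form. Let $\cP_{d,n}$ be the sum of the spaces $\cF_m\otimes\cF_{m-n}$ over $n\leq m\leq d$. It is stable under $\mathsf{w}$. Modulo the image of \eqref{split}, one may replace $g\otimes L_{-n}f$ by $L_ng\otimes f$, which has lower level. Hence, by \eqref{gen} and induction on $d$,
\begin{equation}
\cP_{d,0}=\Cx1+\sum_{n=1}^dW_n^s\,\cP_{d,n}\;.
\label{span}
\end{equation}

Suppose that some probability measure has the moments $\ell_s$. For a finitely supported sequence $(h_k)_{k>0}$, put
\[
\vp_h=\sum_{k>0}(h_k\vp_{-k}+\bar h_k\vp_k)\;,\qquad \sigma=\sum_{k>0}\frac{|h_k|^2}{k}\;,\qquad e_h=\exp\sum_{k>0}h_k\vp_{-k}\;.
\]
The vector $e_h$ lies in the completion of $\cF$, with $\|e_h\|^2=\ex{\sigma/2}$. By \eqref{Shap}, the formal series $\sum_m\tau^m\ell_s(\vp_h^m)/m!$ equals $\ex{\tau^2\sigma/2}(e_{\tau h},R(s)e_{\tau h})$, with $\tau$ a real variable. By \eqref{contr} it converges for all $\tau$. Its even part shows that $\cosh\tau\vp_h$ is integrable, and therefore
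\begin{equation}
\E\,\ex{\vp_h}=\ex{\sigma/2}\,(e_h,R(s)e_h)\;\leq\;\ex{\sigma}\;.
\label{Laplace}
\end{equation}
So there is at most one such measure. Nothing said so far implies that it exists.

\section{Virasoro Ward identities for a gas}
\label{disc}

For $\eps>0$, let
\[
q_1=\ex{-\eps b}\;,\quad q_2=\ex{-\eps/b}\;,\quad p=q_1q_2=\ex{-\eps Q}\;,\quad z=\ex{-\eps s}\;,\quad \kappa_k=(1-q_1^k)(1-q_2^k)\;.
\]
The numbers $q_1,q_2$ lie in the open unit disc, and they are either real or complex conjugate. In both cases $\kappa_k>0$ and $\gamma=(1-p)/\kappa_1>0$. Put
\begin{equation}
\zeta(x)=\frac{(1-x)(1-px)}{(1-q_1x)(1-q_2x)}=\exp\Big(-\sum_{k>0}\frac{\kappa_k}{k}\,x^k\Big)\;.
\label{zeta}
\end{equation}
This rational function has real coefficients and obeys $\zeta(x)=\zeta(1/px)$.

The gas consists of a random number $N$ of points $x_j=\ex{\ii\theta_j}$, with expectation
\begin{equation}
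\E_{\eps,s}[F]=\frac1{Z(z)}\sum_{N\geq0}z^NI_N[F]\;,\qquad
I_N[F]=\frac{\gamma^N}{N!}\int F\,\prod_{i\neq j}\zeta(x_i/x_j)\,\prod_{j=1}^N\frac{\dd\theta_j}{2\pi}\;.
\label{gas}
\end{equation}
Its weight equals $\prod_{i<j}|\zeta(x_i/x_j)|^2$, so it is non-negative for every $Q>0$. The field is minus the particle density, rescaled and shifted:
\begin{equation}
\vp(\theta)=a_\eps-2\pi\eps\sum_{j=1}^N\delta(\theta-\theta_j)\;,\qquad a_\eps=-Q\log\eps+(b-b^{-1})\log b\;.
\label{field}
\end{equation}
The constant $a_\eps$ is real in both regimes. The modes are $\vp_0=a_\eps-\eps N$ and $\vp_k=-\eps\sum_jx_j^{-k}$ for $k\neq0$.

\medskip
{\bf The partition function.} By \cite{BFPRW}, see also \cite[Section 2.6]{FM}, the normalisation is
\begin{equation}
Z(z)=\sum_{N\geq0}z^NI_N[1]=\exp\Big(\sum_{n>0}\frac{1-p^n}{\kappa_n}\,\frac{z^n}{n}\Big)\;,\qquad |z|<1\;.
\label{Zgas}
\end{equation}
It can also be read off from the Hall--Littlewood polynomials with parameter $q_1$, which are the Bethe wave functions \cite{Ts} of the $q$-oscillator chain met in \cite{BKP}. Their Cauchy identity, evaluated at $(x_i)$ and $(q_2/x_j)$, and their orthogonality on the torus \cite[III.4 and VI.9]{Ma} give
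\[
I_N[1]=\sum_{\ell(\lambda)\leq N}\frac{q_2^{|\lambda|}}{(q_1;q_1)_{N-\ell(\lambda)}}\;,\qquad\text{so that}\qquad Z(z)=\frac{1}{(z;q_1)_\infty\,(zq_2;q_2)_\infty}\;.
\]
By \eqref{Zgas}, $N$ has an exponential tail. Since $|\vp_k|\leq\eps N$ for $k\neq0$, all polynomials are integrable.

\medskip
{\bf Dyson--Schwinger equations.} Introduce the formal series
\[
\alpha(w)=\sum_{k>0}\frac{\kappa_k}{k\eps^2}\,\vp_{-k}w^{-k}\;,\qquad
\beta(w)=\sum_{k>0}\frac{\kappa_k}{k\eps^2}\,\vp_{k}w^{k}\;,\qquad
D(w)=\sum_{k\neq0}w^{-k}\pa_k\;,
\]
and write $[\,\cdot\,]_n$ for the coefficient of $w^{-n}$. For $F\in\cP$, the Laurent polynomial $\ex{-\eps D(w)}F$ is the value of $F$ after a particle has been added at $w$. For $n\geq1$, we can therefore define an operator on $\cP$ by
\begin{equation}
W^{\eps,s}_nF=\eps^{-2}\Big[\ex{-\eps\alpha}F+zp^n\,\ex{\eps\alpha}\,\ex{-\eps D}F-z\,\ex{\eps\beta}\,\ex{-\eps D}F\Big]_n\;.
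\label{Weps}
\end{equation}
The gas satisfies the exact identities
\begin{equation}
\E_{\eps,s}\big[W_n^{\eps,s}F\big]=0\;,\qquad n\geq1,\quad F\in\cP\;.
\label{DS}
\end{equation}

To prove them, consider the rational functions
\[
A(w)=\prod_j\zeta(x_j/w)^{-1}\;,\qquad B(w)=A(pw)=\prod_j\zeta(w/x_j)^{-1}\;.
\]
By \eqref{zeta}, the expansion of $A$ at infinity is $\ex{-\eps\alpha}$, and that of $B$ at zero is $\ex{-\eps\beta}$. When the $x_j$ are distinct, the only poles of $A$ are simple ones at $x_j$ and $px_j$. Summing the residues of $w^{n-1}A(w)$ gives
\[
\big[\ex{-\eps\alpha}\big]_n=\gamma^{-1}\sum_jx_j^n\Big(A^{(j)}(x_j)-p^nB^{(j)}(x_j)\Big)\;,
\]
where the superscript means that $x_j$ is removed from the configuration.

Multiply by $F$ and apply $I_{N+1}$. The $N+1$ terms contribute equally. Call $w$ the distinguished particle, and let $A$ and $B$ now refer to the $N$ others. The interaction of $w$ with them is $1/A(w)B(w)$, whence
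\[
I_{N+1}\Big[\big[\ex{-\eps\alpha}\big]_nF\Big]
=I_N\bigg[\oint_{|w|=1}\frac{\dd w}{2\pi\ii w}\;w^n\Big(\frac1{B(w)}-\frac{p^n}{A(w)}\Big)\,\ex{-\eps D(w)}F\bigg]\;.
\]
Now $1/B$ is holomorphic on $|w|\leq1$ and $1/A$ is holomorphic on $|w|\geq1$. Their expansions thus converge on the contour, and the contour integral is the polynomial $[(\ex{\eps\beta}-p^n\ex{\eps\alpha})\ex{-\eps D}F]_n$. Multiply by $z^{N+1}$ and sum over $N\geq0$. Since $[\ex{-\eps\alpha}]_n$ vanishes on the empty configuration, this proves \eqref{DS}.

\medskip
The combination behind \eqref{Weps} is $t(w)=A(pw)+z/A(w)$. If one writes $A(w)=\xi(pw)/\xi(w)$, it is the potential of the three term recursion
\[
\xi(p^2w)-t(w)\,\xi(pw)+z\,\xi(w)=0\;.
\]
This is the discrete Miura transformation of \cite{FRS}. It plays the part of the formula of \cite{BKP} which expresses the diagonal of the Toda$_2$ Lax matrix as a sum of two exponentials.

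\section{The continuum limit}
\label{lim}

We show that, for all $F\in\cP$ and $t>-s$,
\begin{equation}
\lim_{\eps\to0}\E_{\eps,s}\big[\ex{t\vp_0}F\big]=\frac{\cZ(s+t)}{\cZ(s)}\;\ell_{s+t}(F)\;.
\label{limit}
\end{equation}
The factor $\ex{t\vp_0}$ only changes the fugacity:
\[
\E_{\eps,s}\big[\ex{t\vp_0}F\big]=\ex{ta_\eps}\,\frac{Z(\ex{-\eps(s+t)})}{Z(\ex{-\eps s})}\;\E_{\eps,s+t}[F]\;.
\]
We may thus treat the non-zero modes and the zero mode separately.

\medskip
{\bf Non-zero modes.} For a given $F$, only finitely many coefficients of $\alpha$, $\beta$ and $D$ enter \eqref{Weps}, and they have limits because $\kappa_k/\eps^2\to k^2$. Expand the exponentials, $z$ and $p^n$ in $\eps$, leaving $\alpha$ and $\beta$ unexpanded. The terms of order $0$ and $1$ in the bracket are $(1-\eps\beta-\eps nQ)F$, and they contain no $w^{-n}$. The term of order $2$ gives
\[
W_n^{\eps,s}F=\Big[\big(\alpha^2+(\beta-\alpha)D-(nQ+s)\alpha+nQD\big)F\Big]_n+O(\eps)\;.
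\]
Since $\alpha\to\sum_{k>0}k\vp_{-k}w^{-k}$ and $\beta-\alpha\to\sum_{k}k\vp_kw^k$, we obtain
\begin{equation}
W_n^{\eps,s}F\longrightarrow W_n^sF\qquad\text{coefficientwise.}
\label{Wconv}
\end{equation}

Furthermore, $W_n^{\eps,s}$ maps $\cP_{d,n}$ into $\cP_{d,0}$. Indeed, by homogeneity, each monomial of the image has the same level in the positive and in the negative modes. The first two terms of \eqref{Weps} do not raise the level in the positive modes, and the third does not raise the level in the negative ones.

By \eqref{span}, the space $\cP_{d,0}$ has a basis consisting of $1$ and of polynomials $W^s_{n_i}F_i$ with $F_i\in\cP_{d,n_i}$. By \eqref{Wconv}, for small $\eps$ the polynomials $1$ and $W^{\eps,s}_{n_i}F_i$ form a basis too, which tends to the first. By \eqref{DS}, the restriction of $\E_{\eps,s}$ to $\cP_{d,0}$ is the coordinate along $1$ in this basis. It therefore tends to $\ell_s$. On a monomial whose two levels differ, both forms vanish by rotation invariance. Hence $\E_{\eps,s}[F]\to\ell_s(F)$ for all $F\in\cP$.

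\medskip
{\bf The zero mode.} One has $(1-p^n)/\kappa_n=\rho(n\eps)$, where
\[
\rho(u)=1+\frac1{\ex{bu}-1}+\frac1{\ex{u/b}-1}\;.
\]
The function $\rho(u)-Q/u$ is bounded and continuous on $u>0$. By \eqref{Zgas} and convergence of Riemann sums, locally uniformly in $s>0$,
\begin{align*}
\frac{\dd}{\dd s}\log Z(\ex{-\eps s})&=-\eps\sum_{n>0}\rho(n\eps)\,\ex{-sn\eps}\\
&=Q\log(\eps s)-\int_0^\infty\Big(\rho(u)-\frac Qu\Big)\ex{-su}\,\dd u+o(1)\;.
\end{align*}
Binet's formula for $\psi=\Gamma'/\Gamma$, continued analytically to $\mathrm{Re}\,b>0$, reads
\[
\int_0^\infty\Big(\frac1{bu}-\frac1{\ex{bu}-1}\Big)\ex{-su}\,\dd u=\frac1b\Big(\psi\big(1+\tfrac sb\big)-\log\tfrac sb\Big)\;.
\]
Using it for $b$ and for $b^{-1}$, we get
\[
a_\eps+\frac{\dd}{\dd s}\log Z(\ex{-\eps s})\longrightarrow\frac{\dd}{\dd s}\log\cZ(s)\;.
\]
Integration from $s$ to $s+t$ completes the proof of \eqref{limit}.

\medskip
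{\bf The measure.} By \eqref{limit}, the laws of $(\vp_0,\vp_1,\dots)$ are tight in $\R\times\Cx^{\mathbb N}$. By H\"older's inequality, each $\ex{t\vp_0}F$ with $t>-s$ is uniformly integrable as $\eps\to0$. Any limit point $\nu_s$ thus satisfies
\begin{equation}
\int\ex{t\vp_0}F\,\dd\nu_s=\frac{\cZ(s+t)}{\cZ(s)}\;\ell_{s+t}(F)\;,\qquad t>-s\;.
\label{nu}
\end{equation}
These relations fix all joint moments. Together with \eqref{Laplace}, they show that every finite set of modes has a finite Laplace transform near the origin. Hence \eqref{nu} determines $\nu_s$, and the gas converges to it in law and in moments.

The same uniqueness shows that $\cZ(s)\,\ex{t\vp_0}\nu_s=\cZ(s+t)\,\nu_{s+t}$. So the positive measure
\begin{equation}
\fm_Q:=\cZ(s)\,\ex{-s\vp_0}\,\nu_s
\label{defm}
\end{equation}
does not depend on $s$, and it is the only positive measure such that
\begin{equation}
\int\ex{s\vp_0}F\,\dd\fm_Q=\cZ(s)\,\ell_s(F)\;,\qquad s>0,\quad F\in\cP\;.
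\label{char}
\end{equation}
Until Section \ref{regimes}, where it is compared with \eqref{Liouville}, the symbol $\fm_Q$ refers to \eqref{defm}.

The right hand side of \eqref{char} is real analytic in $Q>0$. Indeed, $\ell_s(F)$ is rational and has no pole there, while $\cZ(s)$ is holomorphic in $\mathrm{Re}\,b>0$ and invariant under $b\leftrightarrow b^{-1}$. For instance, under $\nu_s$,
\[
\E|\vp_1|^2=\frac{Q}{Q+s}\;,\qquad
\E|\vp_1|^4=\frac{2Q}{Q+s}\cdot\frac{1+Q(2Q+s)}{1+(Q+s)(2Q+s)}\;.
\]

For every $Q>0$, the variances of the modes are comparable to those of the free field:
\begin{equation}
\frac{6Q^2n}{cn^2+6Qsn-1}\;\leq\;\int|\vp_n|^2\,\dd\nu_s\;\leq\;\frac1n\;,\qquad n\geq1\;.
\label{var}
\end{equation}
To see this, let $C=(1+R(s))/2$, so that $0\leq C\leq1$. By \eqref{Shap}, the integral equals $2(\vp_{-n},C\vp_{-n})$, which gives the upper bound. For $u=L_{-n}(s)1$ one has $Cu=L_{-n}(0)1$, and so
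\[
(\vp_{-n},Cu)=\frac{nQ}2\;,\qquad(u,Cu)=\frac{n^3-n}{12}+\frac{n^2Q(nQ+s)}2\;.
\]
The lower bound is then the Cauchy--Schwarz inequality for $C$. By \eqref{var}, $\fm_Q$ is carried by the Sobolev space $H^{-a}(S^1)$ for every $a>0$.

\section{Diffeomorphism covariance}
\label{diff}

Let $f\in\mathrm{Diff}_+(S^1)$, and join it to the identity by a smooth path $f_t$, $0\leq t\leq1$. For a smooth vector field $v=\sum v_n\ex{\ii n\theta}$, put $\Theta_v=\ii\sum v_n\Theta_n$ and $W^s_v=\ii\sum v_nW^s_n$. For smooth $\vp$, one has
\[
S_f(\vp):=S(\vp^f)-S(\vp)=\int_0^1\Theta_{u_t}(\vp^{f_t})\,\dd t\;,\qquad u_t=\dot f_t/f_t'\;.
\]
By \eqref{Theta} and the rapid decay of the Fourier coefficients of $u_t$, the right hand side is a continuous quadratic polynomial on every $H^{-a}$. This extends $S_f$ to distributions, and by density the extension does not depend on the path. We claim that, for all measurable $G\geq0$,
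\begin{equation}
\int G(\vp^f)\,\ex{-S_f(\vp)}\,\dd\fm_Q(\vp)=\int G\,\dd\fm_Q\;.
\label{cov}
\end{equation}
In particular $\mathrm{Diff}_+(S^1)$ acts by unitary operators on $L^2(\fm_Q)$.

We first enlarge the class of test functions in \eqref{Ward}. Since $W_n^s(\ex{t\vp_0}F)=\ex{t\vp_0}W_n^{s+t}F$, equation \eqref{nu} gives
\begin{equation}
\int W_n^sK\,\dd\nu_s=0\;,\qquad n\in\mathbb Z\;,
\label{WardK}
\end{equation}
for $K=\ex{t\vp_0}F$. By analyticity in $t$ and by \eqref{Laplace}, this extends to imaginary exponentials of finitely many modes. Fourier inversion, truncation and mollification then extend it to bounded $C^1$ functions of finitely many modes with bounded derivatives.

Call $K$ admissible if it is a bounded $C^1$ function on $H^{-2}$, with bounded differential and bounded support. Apply \eqref{WardK} to $K\circ\Pi_m$, where $\Pi_m$ keeps the modes $|k|\leq m$, and let $m\to\infty$. For $\vp\in H^{-1}$ the integrand converges, and it is bounded by $1+\|\vp\|^2_{H^{-1}}$ times a polynomial in $|n|$. This bound is integrable by \eqref{var}. Summing over $n$, we conclude that $\int W_v^sK\,\dd\nu_s=0$ for all admissible $K$ and all smooth $v$.

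Now let $G$ be admissible and set
\[
K_t(\vp)=G(\vp^{f_t})\,\exp\Big(-S_{f_t}(\vp)+s\,(\vp^{f_t})_0-s\vp_0\Big)\;.
\]
The affine maps $\vp\mapsto\vp^{f_t}$ and their inverses are bounded on $H^{-2}$, uniformly in $t$. So $K_t$ is admissible, with uniform bounds. For smooth $\vp$, the product $K_t\,\ex{-S+s\vp_0}$ is a fixed function evaluated at $\vp^{f_t}$. Its $t$-derivative is thus its derivative along the vector field $v_t=\dot f_t\circ f_t^{-1}$, which means that
\[
K_1-K_0=\int_0^1W^s_{v_t}K_t\,\dd t\;.
\]
By continuity this holds on $H^{-1}$. Integrating, we get $\int K_1\,\dd\nu_s=\int G\,\dd\nu_s$. Admissible functions determine the measures on $H^{-2}$ which are finite on bounded sets, so this equality extends to all $G\geq0$. Replacing $G$ by $G\,\ex{-s\vp_0}$ gives \eqref{cov}.

\section{Weak and strong coupling}
\label{regimes}

We use the following standard facts on the chaos $M$ for $0<b<1$ \cite{RV}. It does not depend on the Gaussian martingale used to approximate the free field. It is almost surely non-zero and has no atoms. Under the measure $\Pb(\dd\vp)M(\dd\theta)$, given $\theta$, the field is a free field shifted by $b$ times its covariance with the point $\theta$. We also use Remy's theorem \cite{Re}:
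\begin{equation}
\E_{\Pb}\,|M|^{-t}=\Gamma(1+tb^2)\,\Gamma(1-b^2)^{t}\;,\qquad t>0\;.
\label{FB}
\end{equation}

\medskip
$\bullet$ {\bf Weak coupling.} For $0<b<1$, the measures \eqref{defm} and \eqref{Liouville} coincide.

We have to check \eqref{char} for \eqref{Liouville}. Put $t=s/b$. Integration over $\vp_0$ turns the left hand side into
\[
s^{-1}\,\Gamma(1+s/b)\,\Gamma(1-b^2)^{-t}\;\E_\Pb\big[\,|M|^{-t}F\,\big]\;.
\]
For $F=1$ this equals $\cZ(s)$, by \eqref{FB}. In view of rotation invariance and of the uniqueness of $\ell_s$, it remains to show that $\E_\Pb[\,|M|^{-t}\,W_n^sF\,]=0$ for $n\geq1$.

Let $h=\sum h_k\ex{\ii k\theta}$ be a real trigonometric polynomial with $h_0=0$, and set
\[
F_h=\exp\Big(\sum_{k\neq0}|k|\,h_k\vp_{-k}-S(h)\Big)\;,\qquad Y=\int\ex{bh}\,\dd M\;,\qquad m_j=\frac1Y\int\ex{\ii j\theta}\ex{bh}\,\dd M\;.
\]
The Taylor coefficients of $F_h$ in $h$ span $\cP$. By the Cameron--Martin formula,
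\[
U(h):=\E_\Pb\big[\,|M|^{-t}F_h\,\big]=\E_\Pb\big[Y^{-t}\big]\;.
\]
A direct computation gives $W_n^sF_h=-\mathcal D_nF_h$, where
\[
\mathcal D_n=(nQ+s)\frac{\pa}{\pa h_n}+\sum_{k\neq-n}kh_k\frac{\pa}{\pa h_{k+n}}+ns\,h_{-n}-\sum_{0<j<n}\frac{\pa^2}{\pa h_j\,\pa h_{n-j}}\;.
\]
So it is enough to prove that $\mathcal D_nU=0$. Differentiating $Y^{-t}$ and using $Q=b+b^{-1}$, one finds
\begin{equation}
\mathcal D_nU=-t\,\E_\Pb\bigg[Y^{-t}\Big(nm_n+b\sum_kkh_km_{k+n}+(t+1)b^2\Big(m_n+\sum_{0<j<n}m_jm_{n-j}\Big)\Big)\bigg]\;.
\label{DU}
\end{equation}

Approximate the free field, as $r\uparrow1$, by a Gaussian martingale with covariance $C_r(\theta-\theta')$, where $C_r(\theta)=-2\log|1-r\ex{\ii\theta}|$. Let $M_r$ and $Y_r$ be the corresponding conditional expectations of $M$ and $Y$. The function
\[
\theta\;\longmapsto\;\ex{\ii n\theta+bh(\theta)}\;\E\bigg[\Big(\int\ex{bh(\theta')+b^2C_r(\theta-\theta')}\,\dd M_r(\theta')\Big)^{-t-1}\bigg]
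\]
is smooth and periodic, so its derivative integrates to zero. After undoing the Cameron--Martin shift, this says that
\begin{equation}
\E\bigg[Y_r^{-t}\Big(\big\langle\ex{\ii n\theta}(\ii n+bh')\big\rangle_r-\frac{(t+1)b^2}2\big\langle(\ex{\ii n\theta}-\ex{\ii n\theta'})\,C_r'(\theta-\theta')\big\rangle_r\Big)\bigg]=0\;.
\label{ibp}
\end{equation}
Here $\langle\cdot\rangle_r$ averages $\theta$ and $\theta'$ independently against $\ex{bh}M_r/Y_r$, and we have used that $C_r'$ is odd.

Since $|C_r'(\theta)|\leq|\cot(\theta/2)|$, the kernel in \eqref{ibp} is bounded uniformly in $r$. With $x=\ex{\ii\theta}$ and $y=\ex{\ii\theta'}$, it converges locally uniformly off the diagonal to
\[
-\ii\,(x^n-y^n)\,\frac{x+y}{x-y}=-\ii\Big(x^n+y^n+2\sum_{0<j<n}x^jy^{n-j}\Big)\;.
\]
The measures $M_r$ converge weakly, almost surely, to the atomless measure $M$. The variables $Y_r^{-t}$ are uniformly integrable, by Jensen's inequality and \eqref{FB}. We may therefore let $r\uparrow1$ in \eqref{ibp}, and the result is that \eqref{DU} vanishes.

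\medskip
$\bullet$ {\bf Strong coupling.} For $0<Q<2$, the measure $\fm_Q$ is singular with respect to $\dd\vp_0\otimes\Pb$.

Let $\vp(w)$ denote the harmonic extension of $\vp$ to the unit disc. We show that, for every $Q>0$,
\begin{equation}
\limsup_{|w|\to1}\;\frac{\vp(w)}{-\log(1-|w|)}\;\leq\;Q\qquad\text{$\fm_Q$-almost everywhere.}
\label{thick}
\end{equation}
For $|n|\leq1$ one has $\Theta_n=-Q\,\delta_n\vp_0$. Hence, if $f$ is a M\"obius transformation of the disc with $f(0)=w$,
\[
S_f(\vp)=-Q\big((\vp^f)_0-\vp_0\big)\;,\qquad(\vp^f)_0=\vp(w)+Q\log(1-|w|^2)\;.
\]
Take $a>Q$ and $G=\ex{(a-Q)\vp_0}$ in \eqref{cov}. This gives
\[
\int(1-|w|^2)^{aQ}\,\ex{a\vp(w)}\,\ex{-Q\vp_0}\,\dd\fm_Q=\cZ(a-Q)\;,\qquad|w|<1\;.
\]
Integrating over $w$, we see that $(1-|w|^2)^{aQ}\ex{a\vp(w)}$ is integrable on the disc for almost every $\vp$. The function $\ex{a\vp}$ is subharmonic. Its mean value inequality, on the disc of centre $w$ and radius $(1-|w|)/2$, yields
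\[
\ex{a\vp(w)}\leq \mathrm{const}(\vp,a)\,(1-|w|)^{-aQ-2}\;.
\]
Letting $a\to\infty$ proves \eqref{thick}.

When $Q<2$, the free field violates \eqref{thick} almost surely. Indeed, pick $b'\in(Q/2,1)$ and sample $\theta$ from the chaos with parameter $b'$. Under the weighted measure recalled above, $\vp(r\ex{\ii\theta})-\vp_0$ is Gaussian with mean $-2b'\log(1-r)$ and variance $-2\log(1-r^2)$. By the Borel--Cantelli lemma, the ratio in \eqref{thick} tends to $2b'>Q$ along $r=1-2^{-k}$. As the chaos is almost surely non-zero, such a point $\theta$ exists $\Pb$-almost surely. This proves (iv) and completes the proof of the theorem.

\section*{Conclusion}

We have obtained the boundary Liouville field, for every $c>1$, as the continuum limit of one explicit gas, and with it an integral representation of the Shapovalov form for all $\Delta<(c-1)/24$. At $c=25$ the moments remain analytic in $Q$ and the measure remains positive and covariant. What changes there is its relation to the free field, whose points of thickness greater than $Q$ are absent at strong coupling.

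We have not treated a bulk cosmological constant, the Markov property for $c<25$, or central charges outside $(1,\infty)$. It would be particularly interesting to find a positive discretisation of the same kind for the bulk theory.

\begin{thebibliography}{99}

\bibitem{AG} M. Ang, E. Gwynne, {\it Supercritical Liouville quantum gravity and CLE$_4$.} arXiv:2308.11832.

\bibitem{AMOS} H. Awata, Y. Matsuo, S. Odake, J. Shiraishi, {\it Collective field theory, Calogero--Sutherland model and generalized matrix models.} Phys. Lett. B347 (1995) 49.

\bibitem{Ba} O. Babelon, {\it Exchange formula and lattice deformation of the Virasoro algebra.} Phys. Lett. B238 (1990) 234.

\bibitem{BKP} O. Babelon, K. K. Kozlowski, V. Pasquier, {\it The Toda$_2$ chain.} Lett. Math. Phys. 109 (2019).

\bibitem{BJ} G. Baverez, A. Jego, {\it Conformal welding and the matter--Liouville--ghost factorisation.} arXiv:2502.17076.

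\bibitem{BFPRW} Yu. Berest, G. Felder, A. Patotski, A. Ramadoss, T. Willwacher, {\it Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism.} J. Eur. Math. Soc. 19 (2017) 2811.

\bibitem{BGS} M. Bhatia, E. Gwynne, J. Sung, {\it Area measures and branched polymers in supercritical Liouville quantum gravity.} arXiv:2410.12693.

\bibitem{BGG} A. Borodin, V. Gorin, A. Guionnet, {\it Gaussian asymptotics of discrete $\beta$-ensembles.} Publ. Math. IH\'ES 125 (2017) 1.

\bibitem{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas, {\it Liouville quantum gravity on the Riemann sphere.} Comm. Math. Phys. 342 (2016) 869.

\bibitem{FKV} L. D. Faddeev, R. M. Kashaev, A. Yu. Volkov, {\it Strongly coupled quantum discrete Liouville theory. I.} Comm. Math. Phys. 219 (2001) 199.

\bibitem{FZZ} V. Fateev, A. Zamolodchikov, Al. Zamolodchikov, {\it Boundary Liouville field theory I.} arXiv:hep-th/0001012.

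\bibitem{FM} G. Felder, M. M\"uller-Lennert, {\it Analyticity of Nekrasov partition functions.} Comm. Math. Phys. 364 (2018) 683, arXiv:1709.05232.

\bibitem{FRS} E. Frenkel, N. Reshetikhin, M. Semenov-Tian-Shansky, {\it Drinfeld--Sokolov reduction for difference operators and deformations of W-algebras I.} Comm. Math. Phys. 192 (1998) 605.

\bibitem{FB} Y. V. Fyodorov, J.-P. Bouchaud, {\it Freezing and extreme-value statistics in a random energy model with logarithmically correlated potential.} J. Phys. A 41 (2008) 372001.

\bibitem{FLR} Y. V. Fyodorov, P. Le Doussal, A. Rosso, {\it Statistical mechanics of logarithmic REM: duality, freezing and extreme value statistics of $1/f$ noises generated by Gaussian free fields.} J. Stat. Mech. (2009) P10005.

\bibitem{GN} J.-L. Gervais, A. Neveu, {\it Novel triangle relation and absence of tachyons in Liouville string field theory.} Nucl. Phys. B238 (1984) 125.

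\bibitem{GHPR} E. Gwynne, N. Holden, J. Pfeffer, G. Remy, {\it Liouville quantum gravity with matter central charge in $(1,25)$: a probabilistic approach.} arXiv:1903.09111.

\bibitem{HRV} Y. Huang, R. Rhodes, V. Vargas, {\it Liouville quantum gravity on the unit disk.} arXiv:1502.04343.

\bibitem{KR} V. Kac, A. Raina, {\it Bombay lectures on highest weight representations of infinite dimensional Lie algebras.} World Scientific (1987).

\bibitem{KP} T. Kimura, V. Pestun, {\it Quiver W-algebras.} Lett. Math. Phys. 108 (2018) 1351.

\bibitem{Ma} I. G. Macdonald, {\it Symmetric functions and Hall polynomials.} Second edition, Oxford University Press (1995).

\bibitem{MO} D. Maulik, A. Okounkov, {\it Quantum groups and quantum cohomology.} Ast\'erisque 408 (2019).

\bibitem{MNS} G. Moore, N. Nekrasov, S. Shatashvili, {\it D-particle bound states and generalized instantons.} Comm. Math. Phys. 209 (2000) 77.

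\bibitem{Ne} N. Nekrasov, {\it BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters.} JHEP 03 (2016) 181.

\bibitem{Re} G. Remy, {\it The Fyodorov--Bouchaud formula and Liouville conformal field theory.} Duke Math. J. 169 (2020) 177, arXiv:1710.06897.

\bibitem{RV} R. Rhodes, V. Vargas, {\it Gaussian multiplicative chaos and applications: a review.} Probab. Surveys 11 (2014) 315.

\bibitem{Te} J. Teschner, {\it Remarks on Liouville theory with boundary.} arXiv:hep-th/0009138.

\bibitem{Ts} N. Tsilevich, {\it Quantum inverse scattering method for the $q$-boson model and symmetric functions.} Funct. Anal. Appl. 40 (2006) 207.

\bibitem{ZZ} A. Zamolodchikov, Al. Zamolodchikov, {\it Conformal bootstrap in Liouville field theory.} Nucl. Phys. B477 (1996) 577.

\end{thebibliography}
\end{document}
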